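\documentclass[12pt, leqno]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\HH}{{\mathfrak H}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\ca}{{\mathfrak a}}
\def\dist{\operatorname{dist}}
\def\Jac{\operatorname{Jac}}
\def\Lie{\operatorname{Lie}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\title{Iterated integrals and the completeness of higher order Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\noindent{\bf Abstract.} Higher order automorphic forms grew out of
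Eisenstein series formed with modular symbols. We show that such series
account for all Maass forms. For a Fuchsian group of finite covolume with
cusps and positive genus, every parabolically invariant Maass form of any
order is a linear combination of Laurent coefficients of Eisenstein series
formed with Chen's iterated integrals. This includes every classical Maass
cusp form. The proof also shows that the cuspidal spectrum and, for modular
groups, the Riemann zeros are reached by analytic continuation of the pole
at $s=1$.

\section{Introduction}

Goldfeld \cite{G} studied modular symbols by inserting them into an
Eisenstein series. The resulting functions are automorphic forms of higher
order. Diamantis and Sreekantan \cite{DS} classified the smooth forms of
every order: they are sums of products of invariant functions with iterated
integrals. Such products are rarely eigenfunctions of the Laplacian.
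Bruggeman and Diamantis \cite{BD} determined the linear structure of the
spaces of eigenfunctions by an inductive method, and Chinta, Horozov and
O'Sullivan \cite{CHO} gave explicit examples by forming Eisenstein series
with iterated integrals. It is natural to ask which Maass forms come from
series of this kind.

In the classical theory, Laurent coefficients of Eisenstein series span only
a complement to the cusp forms (see \cite{F} for arithmetic groups in
general). Goldfeld's series, however, can have a cusp form as a residue
(\cite{O}, \cite{P}). The coefficient is the $L$-value which appears in the
work of Phillips and Sarnak on the destruction of cusp forms, and it may
vanish. Petridis and Risager \cite{PR2} proved that the series formed with
some power of a modular symbol has a pole at a given embedded eigenvalue
exactly when a cusp form with that eigenvalue is destroyed by the
corresponding deformation. Their criterion leaves open whether such a pole
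always exists for some choice of symbol.

We prove that it does, and that nothing at all is missed
(Theorem~\ref{main}). If the group has positive genus, {\it every
parabolically invariant higher order Maass form is a linear combination of
Laurent coefficients of Eisenstein series formed with iterated integrals.}
For a classical cusp form, products of ordinary modular symbols suffice, and
only principal parts are needed. We assume nothing about arithmeticity,
multiplicities of eigenvalues or non-vanishing of $L$-values. In genus zero
there are no modular symbols and the statement fails whenever a cusp form
exists, but one can pass to a subgroup. Thus every Maass cusp form for
PSL$_2(\ZZ)$ is obtained from the modular symbols of the elliptic curve
$X_0(11)$.

Eisenstein series formed with modular symbols are Taylor coefficients of
Eisenstein series twisted by a character. We let the character become
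non-unitary and very large, and show that all resonances, for all
characters, form a single irreducible variety (Theorem~\ref{irred}). The
germ of this variety at $s=1$ governs the distribution of modular symbols
(cf.\ \cite{PR1}). By irreducibility it also determines every Maass
eigenvalue and, for subgroups of PSL$_2(\ZZ)$, every non-trivial zero of
$\zeta(s)$ (Corollary~\ref{cont}).

The idea of proving irreducibility from the behaviour at infinity is due to
Kn\"orrer and Trubowitz \cite{KT}, who treated periodic Schr\"odinger
operators in the plane; see \cite{K} for a survey. The use of holomorphic
Morse phases is taken from work on inverse problems (\cite{B}, \cite{GT}),
and the truncation of cusps follows \cite{LP}.

\section{Higher order Maass forms}

Let $\Gamma\subset$ PSL$_2(\R)$ be a Fuchsian group of finite covolume with
$m\ge1$ inequivalent cusps $\ca$ and scaling matrices $\sigma_\ca$. Let $X$
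be the compact Riemann surface obtained by adding the cusps to
$\Gamma\backslash\HH$. {\it We assume throughout that $X$ has genus
$g\ge1$.} The group $\pi_1=\pi_1(X)$ is the quotient of $\Gamma$ by the
subgroup generated by its parabolic and elliptic elements. Put
$\Delta=-y^2(\partial_x^2+\partial_y^2)$ and $\lambda(s)=s(1-s)$.

A {\it higher order Maass form} with eigenvalue $\lambda_0$ is a smooth
function $f$ on $\HH$ such that
\begin{itemize}
\item $f$ is killed by a power of the augmentation ideal of $\C[\Gamma]$ and
is invariant under all parabolic elements;
\item $f$ is killed by a power of $\Delta-\lambda_0$;
\item each $f(\gamma\sigma_\ca z)$, $\gamma\in\Gamma$, grows at most
polynomially as $y\to\infty$.
\end{itemize}
We denote their space by $\mathcal A(\lambda_0)$. A unipotent operator of
finite order is trivial, so $\Gamma$ acts on this space through $\pi_1$.

Let $\I$ be the algebra of functions on $\pi_1$ which vanish on some power
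of the augmentation ideal. By Chen's theorem \cite{C}, these are the
homotopy invariant iterated integrals on loops in $X$. Let $\PP\subset\I$ be
the algebra of polynomials in the modular symbols
$\gamma\mapsto\int_\gamma\nu$, where $\nu\in V:=H^1(X,\C)$. Under right
translation, both algebras are unions of finite dimensional unipotent
$\pi_1$-modules. For $I\in\I$ we set
$$E_\ca(z,s;I)=\sum_{\gamma\in\Gamma_\ca\backslash\Gamma}
I(\gamma)\Im(\sigma_\ca^{-1}\gamma z)^s .$$

It is convenient to work with functions $u:\HH\to M$ satisfying
$u(\gamma z)=\gamma u(z)$, where $M$ is a finite dimensional $\pi_1$-module,
either unipotent or of dimension one. For unipotent $M$ and $v\in M$, put
$${\bf E}_\ca(z,s;v)=\sum_{\gamma\in\Gamma_\ca\backslash\Gamma}
\gamma^{-1}v\,\Im(\sigma_\ca^{-1}\gamma z)^s .$$
The series $E_\ca(z,s;I)$ are the coordinates of these. They converge for
$\Re s>1$ and have polynomial growth. Indeed, parallel transport in a
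unipotent flat bundle on $X$ grows polynomially with the length of the path,
and a smooth metric on $X$ is dominated by the hyperbolic one. The twist
therefore costs only a power of $1+|\log\Im(\sigma_\ca^{-1}\gamma z)|$.

Let $X_Y$ be $\Gamma\backslash\HH$ with the regions $y>Y$ of the cusps
removed. In each cusp write $u=\sum_l u_l(y)e^{2\pi ilx}$. For $l\ne0$ let
$w_l(y)=\sqrt y\,K_{s-1/2}(2\pi|l|y)$. If $s$ is bounded and $Y$ is large,
then $w_l(Y)\neq0$ and, uniformly in $l$,
\begin{equation}\label{DN}
N_l:=w_l'(Y)/w_l(Y)=-2\pi|l|+O(Y^{-2}).
\end{equation}
Put $N_0=(1-s)/Y$. On the Sobolev space $H^2(X_Y;M)$ define
\begin{align*}
P_su&=\Big((\Delta-\lambda(s))u,\ \sum_{l\ne0}
\big(u_l'(Y)-N_lu_l(Y)\big)e^{2\pi ilx}\Big),\\
\iota_su&=\big(u_0'(Y)-N_0u_0(Y)\big)_\ca\in M^m.
\end{align*}
The target of $P_s$ is the sum of $L^2(X_Y;M)$ and, for each cusp, the space
of $H^{1/2}$ functions of mean zero on the boundary circle. The boundary
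condition $\partial_y+|D_x|$ is elliptic and coercive, so $(P_s,\iota_s)$ is
a holomorphic family of Fredholm operators of index $0$.

Extending each Fourier mode identifies $\ker P_s$ with the space of
$\lambda(s)$-eigenfunctions of polynomial growth. The condition $\iota_su=0$
says that all constant terms are multiples of $y^{1-s}$. We then call $u$
{\it outgoing}.

For $\nu\in V$ let $P_{s,\nu}$ be the operator for the character
$\chi_\nu(\gamma)=\exp\int_\gamma\nu$. Represent a basis of $V$ by closed
forms vanishing near the cusps and conjugate by $\exp\int\nu$. This makes
$P_{s,\nu}$ a holomorphic family on fixed Hilbert spaces. Set
\begin{align*}
Z&=\{(s,\nu):\ \text{there is a non-zero outgoing eigenfunction for }\chi_\nu\},\\
Z_{\rm c}&=\{(s,\nu):\ P_{s,\nu}\text{ is not surjective}\}\subset Z.
\end{align*}
The second condition means $\dim\ker P_{s,\nu}>m$, so neither set depends on
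$Y$. Both are invariant under $\LL=2\pi iH^1(X,\ZZ)$. We write
$V=\Omega\oplus\bar\Omega$, where $\Omega$ is the space of holomorphic
$1$-forms on $X$.

\begin{prop}\label{basic}
{\rm(a)} $Z$ is an analytic hypersurface of $\C\times V$ which meets
$\C\times\{0\}$ in a discrete set, and $Z_{\rm c}$ is an analytic subset.

{\rm(b)} $Z$ contains $\{1\}\times\Omega$ and $\{1\}\times\bar\Omega$. Near
$(1,0)$ it is the graph of a holomorphic function $s(\nu)$, and
$(1,0)\notin Z_{\rm c}$.

{\rm(c)} For unipotent $M$, the series ${\bf E}_\ca$ continue
meromorphically to $\C$. If $(s,0)\notin Z$, every $u\in\ker P_s$ satisfies
\begin{equation}\label{eis}
(2s-1)Y^{s-1}u=\sum_\ca{\bf E}_\ca\big(z,s;(\iota_su)_\ca\big).
\end{equation}
\end{prop}

\begin{proof}
A holomorphic Fredholm family is locally equivalent to the direct sum of an
identity operator and a holomorphic matrix. So $Z$ is locally defined by a
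determinant, and $Z_{\rm c}$ by minors. Since $\Delta\ge0$ on $L^2$, we have
$(2,0)\notin Z$. This proves (a).

For $\nu$ in $\Omega$ or $\bar\Omega$, the function $\exp\int\nu$ is
harmonic and bounded in each cusp, so $(1,\nu)\in Z$. An invariant harmonic
function of polynomial growth has constant terms $a_\ca y+b_\ca$ with
$\sum a_\ca=0$, and it is constant if all $a_\ca$ vanish. Hence
$\dim\ker P_{1,0}\le m$, and the outgoing eigenfunctions at $(1,0)$ are the
constants. If the determinant had a multiple zero in $s$ there, some $u$
would satisfy the differentiated equations $\Delta u=-1$ and
$u_0'(Y)=-1/Y$. Green's formula would give $-{\rm area}(X_Y)=m/Y$, which is
absurd. This proves (b).

A unipotent $M$ has a filtration with trivial quotients. So $(P_s,\iota_s)$
is invertible when $(s,0)\notin Z$, and its inverse is meromorphic. For
$\Re s>1$, the series ${\bf E}_\ca(z,s;v)$ lies in $\ker P_s$, and its image
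under $\iota_s$ is $(2s-1)Y^{s-1}v$ at $\ca$ and $0$ at the other cusps.
This gives (c).
\end{proof}

The classification in Section 5 needs $Z_{\rm c}$ to have codimension at
least two everywhere. By (b), this will follow if $Z/\LL$ is irreducible. To
prove that, we first describe $Z$ near infinity.

\section{Large characters}

There is a lattice $\Lambda\subset\Omega$ with
$\LL=\{\tau-\bar\tau:\tau\in\Lambda\}$. For $\tau\in\Lambda$, the function
$e_\tau(z)=\exp\int_{z_0}^z(\tau-\bar\tau)$ is single valued on $X$ and has
modulus $1$.

Fix $\omega\in\Omega$ with simple zeros $p_1,\dots,p_{2g-2}$, none of them a
cusp or an elliptic point. We evaluate forms at $p_k$ in a fixed local
coordinate. A sequence in $\Omega$ {\it tends to infinity along $\omega$} if
its norms tend to infinity and the lines it spans tend to $\C\omega$. Choose
a basis $\theta_1=\omega,\theta_2,\dots,\theta_g$ of $\Omega$, and use the
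coordinates $\beta_i=\int_X\theta_i\wedge\beta$ on $\bar\Omega$.

For small $\beta\in\bar\Omega$, every $(0,1)$-form $h$ can be written
uniquely as
$$h=(\bar\partial+\beta)Qh+\Pi h,$$
where $Qh$ has mean zero for a fixed smooth area form and
$\Pi h\in\bar\Omega$. We have $(\Pi h)_i=\int_X\theta_i^\beta\wedge h$ for
smooth $(1,0)$-forms $\theta_i^\beta$, holomorphic in $\beta$, with
$\theta_i^0=\theta_i$.

For $\eta\in\Omega\setminus\Lambda$, the operator $\partial+\eta$ from
$(0,1)$-forms to $2$-forms is surjective and its kernel has dimension $g-1$.
Locally in $\eta$, choose a pseudodifferential right inverse $R$ and a basis
$b_1^\eta,\dots,b_{g-1}^\eta$ of the kernel, both holomorphic in $\eta$.
Given non-zero constants $\kappa_k$, put
\begin{equation}\label{limit}
A_{ij}(\eta,\beta)=\sum_{k=1}^{2g-2}\kappa_k\,\theta_i^\beta(p_k)\,b_j^\eta(p_k),
\qquad F(\eta,\beta)=\det\big(\beta\,\big|\,A(\eta,\beta)\big).
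\end{equation}
Here the column $(\beta_i)$ is adjoined to the $g\times(g-1)$ matrix $A$.
When $g=1$ we have $F=\beta_1$.

\begin{prop}\label{asym}
Let $\tau_n\in\Lambda$ tend to infinity along $\omega$, let
$\eta_0\notin\Lambda$, and let $s$ range over a fixed disc. After passing to
a subsequence, there are holomorphic functions $F_n(s,\eta,\beta)$, defined
for $(\eta,\beta)$ in a fixed neighbourhood of $(\eta_0,0)$, such that
$$F_n(s,\eta,\beta)=0\iff(s,\tau_n+\eta+\beta)\in Z,$$
and $F_n\to F$ uniformly for some non-zero $\kappa_k$.

If $g=1$ and $\beta_0\notin\bar\Lambda$, then
$(s,\tau_n+\eta+\beta)\notin Z$ for large $n$ and all $(\eta,\beta)$ in a
fixed neighbourhood of $(\eta_0,\beta_0)$.
\end{prop}

\begin{proof}
Write $t=|\tau_n|$, $e=e_{\tau_n}$ and $\nu=\tau_n+\eta+\beta$. Take
$Y=(\log t)/2\pi$, so that the removed cusps are the discs $|q|<1/t$, where
$q=\exp(2\pi i(x+iy))$.

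Replace an outgoing eigenfunction inside these discs by the harmonic
function with the same boundary values. The result is continuous and
satisfies $\partial\bar\partial u=\W u$ on $X$, where $\W u$ is a fixed
constant multiple of the measure
$$\lambda(s)\,u\,\frac{dx\,dy}{y^2}\Big|_{X_Y}
+\sum_\ca\sum_{l\in\ZZ}(N_l+2\pi|l|)\,u_l(Y)e^{2\pi ilx}\,dx\Big|_{y=Y}.$$
Conversely, matching Fourier modes shows that every continuous solution
arises in this way from a unique outgoing eigenfunction.

Put $u=a\exp\int\nu$, with $a\in C(X)$. Since
$\partial+\tau_n=\bar e\,\partial\,e$, the equation becomes
\begin{equation}\label{eq}
(\partial+\eta)\,e\,(\bar\partial+\beta)a=e\,\W_na,
\end{equation}
where $\W_n$ is the conjugate of $\W$ by $\exp\int\nu$. This exponential
varies by a bounded factor on each disc. So by \eqref{DN}, if
$\|a\|_\infty\le1$, the measure $\W_na$ has bounded density with respect to
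hyperbolic area on $X_Y$, and a density of norm $O(1/Y)$ in $L^2(dx)$ on the
circles.

Let $c_0$ be the mean of $a$. Equation \eqref{eq} says that
$e(\bar\partial+\beta)a=b+R(e\W_na)$ for some $b=\sum c_jb_j^\eta$. This is
equivalent to
\begin{equation}\label{system}
a=c_0+Q(\bar eb)+K_na,\qquad c_0\beta=\Pi(\bar eb)+T_na,
\end{equation}
where $K_n=Q\bar eRe\W_n$ and $T_n=\Pi\bar eRe\W_n$. We claim that, for the
supremum norm and uniformly in the parameters,
\begin{equation}\label{est}
\|Q(\bar eb_j^\eta)\|\ll t^{-1/2},\qquad \|T_n\|=o(t^{-1/2}),\qquad
\|K_n\|=o(1).
\end{equation}

In local coordinates the kernels of $Q$ and $R$ are smooth functions divided
by $z-w$ and by $\bar w-\bar z'$ respectively. Locally
$\bar e=\exp(it\psi)$, with $\psi$ bounded in $C^\infty$ and
$|d\psi(w)|\asymp\rho(w)$. Here $\rho$ is the distance to the zeros of
$\tau_n$, and $\rho=1$ if $g=1$. Let $I(z)$ be the integral over $w$ of
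$\bar e(w)$ against one of these kernels, with singularity at $z$, times a
smooth form. Cut out smoothly the discs of radius $\epsilon$ about $z$ and
the zeros of $\tau_n$, and integrate by parts once on the rest. This gives
$$I(z)\ll\epsilon+\frac1t\int_{|w-z|,\,\rho(w)>\epsilon}
\Big(\frac1{|w-z|^2\rho(w)}+\frac1{|w-z|\rho(w)^2}\Big)\,d^2w .$$
With $\epsilon=t^{-1/2}$ we get $I(z)\ll t^{-1/2}$, which is the first
estimate. With $\epsilon=1/t$ we get $I(z)\ll_\delta t^{-1}\log t$ at
distance at least $\delta$ from the $p_k$. The measure $\W_na$ has total
mass $O(1)$, and mass $O(\delta^2)$ within $\delta$ of the $p_k$. The second
estimate follows.

For the third, let $k_n(z,z')$ be the kernel of $Q\bar eR$. It is
$O(1+|\log|z-z'||)$. By the bound for $I$, it tends to $0$ uniformly on
$|z-z'|\ge\delta$. Outside the discs $|q|<\delta$, hyperbolic area has a
density in $L^p(X)$ for some $p>1$, so that region contributes $o(1)$ to
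$\|K_n\|$. For $z'$ inside these discs there is no critical point nearby.
Cutting out discs of radius $1/t$ about $z$ and $z'$ and integrating by
parts gives
$$k_n(z,z')\ll1+\log^+\frac1{t|z-z'|}.$$
The annulus $1/t<|q|<\delta$ has hyperbolic area $O(1/|\log\delta|)$, and
the density there is $O(t^2/Y^2)$. So it contributes
$O(1/|\log\delta|+Y^{-2})$. The circles contribute $O(1/Y)$ by the
Cauchy--Schwarz inequality. As $\delta$ is arbitrary, \eqref{est} is proved.

We can now solve the first equation of \eqref{system} for $a$. The second
becomes a square linear system in $c_0,\dots,c_{g-1}$, whose solutions
correspond bijectively to those of \eqref{eq}. By \eqref{est} its first
column is $\beta+o(1)$, and the others are $-\Pi(\bar eb_j^\eta)+o(1/t)$.
The critical points of $\psi$ are uniformly non-degenerate and tend to the
$p_k$. By stationary phase, $t\,\Pi(\bar eb_j^\eta)_i\to A_{ij}$ along a
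subsequence, with non-zero $\kappa_k$. We take $F_n$ to be $(-t)^{g-1}$
times the determinant.

If $g=1$ and $\beta\notin\bar\Lambda$, then $\bar\partial+\beta$ is
invertible. Taking $Q$ to be its inverse, \eqref{eq} reads $a=K_na$, and so
$a=0$.
\end{proof}

For the rest of this section let $g\ge2$. The first row of $A$ vanishes at
$\beta=0$, so
\begin{equation}\label{linear}
F=\beta_1D(\eta)+O(|\beta|^2),\qquad D(\eta)=\det\big(A_{ij}(\eta,0)\big)_{i\ge2}.
\end{equation}
We shall show that $D$ has no repeated factor when $\omega$ is well chosen.

Call a set $S$ of $g-1$ indices {\it admissible} if $p_S=\sum_{k\in S}p_k$
satisfies $h^0(p_S)=1$. Equivalently,
$\det(\theta_i(p_k))_{i\ge2,\,k\in S}\ne0$. Admissible sets exist, because
only multiples of $\omega$ vanish at all the $p_k$. Call $\omega$
{\it general} if, for all distinct admissible $S$ and $S'$, the class of
$p_S-p_{S'}$ lies in no algebraic subgroup of $\Jac X$ of dimension at most
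$1$.

\begin{lem}\label{general}
General forms $\omega$ exist.
\end{lem}

\begin{proof}
There are countably many such subgroups $B$. By Baire's theorem it suffices
to show that $p_S-p_{S'}\in B$ cannot hold on an open set of forms $\omega$.
Suppose it does. The classes $p_S$ and $p_{S'}$ are smooth points of the
theta divisor $\Theta\subset{\rm Pic}^{g-1}X$, and the tangent space at both
is the annihilator of $\omega$. As $\omega$ varies, $p_S$ fills an open
subset of $\Theta$. The differential of $p_S-p_{S'}$ takes values in
$\Lie B\cap\omega^\perp$, which is zero for generic $\omega$. So
$p_S-p_{S'}$ is constant, and translation by it preserves $\Theta$. It is
therefore zero, and $h^0(p_S)=1$ gives $S=S'$.
\end{proof}

We need the following form of the Ax--Schanuel theorem.

\begin{thm}[Ax \cite{A}; see also \cite{Ki}]\label{ax}
Let $G$ be a complex semi-abelian variety and $\Sigma$ an irreducible
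analytic germ in $\Lie G$. Suppose that $\exp\Sigma$ lies in no coset of a
proper algebraic subgroup. Then the Zariski closure of
$\{(x,\exp x):x\in\Sigma\}$ in $\Lie G\times G$ has dimension at least
$\dim G+\dim\Sigma$.
\end{thm}

\begin{lem}\label{squarefree}
If $\omega$ is general, then for any non-zero $\kappa_k$ the function $D$ is
not identically zero and its divisor is reduced.
\end{lem}

\begin{proof}
Put $\xi=\bar\eta$, and let $L_\xi$ be the trivial smooth line bundle with
holomorphic structure $\bar\partial+\xi$. Multiplication by $e_\tau$
identifies $L_\xi$ with $L_{\xi+\bar\tau}$. This gives a Poincar\'e bundle
over $\Jac X=\bar\Omega/\bar\Lambda$, whose restriction to $p_k$ is the flat
unitary bundle with character $\bar\tau\mapsto e_\tau(p_k)$. Let $U_S$ be the
product of these flat bundles over $k\in S$.

The conjugates $h_j$ of the $b_j^\eta$ form a basis of
$H^0(K_X\otimes L_\xi)$. By the Cauchy--Binet formula,
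$$f:=\bar D=\sum_{S\text{ admissible}}c_Sf_S,\qquad
f_S=\det\big(h_j(p_k)\big)_{k\in S},\qquad c_S\ne0.$$
Each $f_S$ is a section of $\mathcal L\otimes U_S$, where $\mathcal L^{-1}$
is the determinant of the bundle $H^0(K_X\otimes L_\xi)$, extended across
the origin. The sum is formed on $\bar\Omega$, using the flat
trivializations of the $U_S$. The section $f_S$ is the usual determinantal
equation of the locus $h^0(K_X\otimes L_\xi(-p_S))>0$. So its divisor is a
translate of $\Theta$, and is reduced, irreducible and ample.

Under the principal polarization, $U_SU_{S'}^{-1}$ corresponds to
$\pm(p_S-p_{S'})$. For $S\ne S'$ it therefore has infinite order, and is
non-trivial on every abelian subvariety $B$ of codimension one. On a coset
of $\Lie B$, the $f_S$ are non-zero and transform by distinct characters
under the lattice of $B$. Hence
\begin{equation}\label{coset}
f\text{ does not vanish identically on any coset of }\Lie B.
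\end{equation}
The same argument on $\bar\Omega$ shows that $f\neq0$.

Choose a sublattice $\Lambda'\subset\bar\Lambda$ of finite index on which
the characters of the $U_S$ generate a free abelian group, with basis
$\psi_1,\dots,\psi_r$. Put $J=\bar\Omega/\Lambda'$ and
$$G=\big(\bar\Omega\times(\C^\times)^r\big)\big/
\{(\ell,\psi_1(\ell),\dots,\psi_r(\ell)):\ell\in\Lambda'\}.$$
This is a semi-abelian variety over $J$. For $0\ne{\bf n}\in\ZZ^r$, the flat
unitary bundle $\psi^{\bf n}$ on $J$ is not holomorphically trivial. So $G$
has no non-trivial algebraic character, and no proper algebraic subgroup of
$G$ maps onto $J$. In particular the image of $\bar\Omega$ is Zariski dense
in $G$. The section $f$ is the restriction of an algebraic section
$\hat f=\sum c_Sf_Sz^{{\bf n}_S}$ of the pull-back of $\mathcal L$ to $G$,
and the exponents ${\bf n}_S$ are distinct.

Suppose that $f$ and $df$ vanish on an irreducible hypersurface
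$\Sigma\subset\bar\Omega$. Let $N$ be the Zariski closure of its image in
$G$. If $N$ lay in a coset of a proper subgroup, then $\Sigma$ would be a
coset of some $\Lie B$, contrary to \eqref{coset}. Theorem~\ref{ax} now
gives $g+\dim N\ge\dim G+g-1$. Thus $N$ is a component of the divisor of
$\hat f$.

The derivatives of $\hat f$ in the directions of $\bar\Omega$ vanish on $N$.
If $N$ had multiplicity one, it would be invariant under $\bar\Omega$,
contrary to Zariski density. So $\hat f=\sigma^2\sigma'$, where $\sigma$ is
a section with divisor $N$. Every line bundle on the torus bundle $G$ comes
from $J$. Hence $\sigma$ is a Laurent polynomial
$\sum\sigma_{\bf n}z^{\bf n}$, with $\sigma_{\bf n}$ a section of
$\mathcal M\otimes\psi^{-\bf n}$ for one line bundle $\mathcal M$ on $J$.

Order the exponents lexicographically. The highest and lowest coefficients
of $\hat f$ have reduced divisors, so the highest and lowest coefficients of
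$\sigma$ have no zeros. Their line bundles are then both trivial, and so
their exponents coincide. Thus $\sigma$ has no zeros, a contradiction.
\end{proof}

\begin{prop}\label{germ}
If $\omega$ is general, the germ of $F$ at $(\eta_0,0)$ is not a product of
two non-units, for any $\eta_0\notin\Lambda$ and any non-zero $\kappa_k$.
\end{prop}

\begin{proof}
Write $\theta_1^\beta=\omega+\dot\theta(\beta)+O(|\beta|^2)$. We first show
that
\begin{equation}\label{iso}
\{\beta:\beta_1=0\}\longrightarrow\C^{2g-2}\big/
\{(\theta(p_k))_k:\theta\in\Omega\},\qquad
\beta\longmapsto(\dot\theta(\beta)(p_k))_k,
\end{equation}
is an isomorphism. Both sides have dimension $g-1$. We have
$\int\theta_1^\beta\wedge(\bar\partial+\beta)a=0$ for $a$ of mean zero.
Differentiating gives $\bar\partial\dot\theta(\beta)=\beta\wedge\omega$ when
$\beta_1=0$. If $\dot\theta(\beta)-\theta$ vanishes at all $p_k$ for some
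$\theta\in\Omega$, then $(\dot\theta(\beta)-\theta)/\omega$ is a smooth
function with $\bar\partial$-derivative $\beta$. This forces $\beta=0$, as
required.

Now suppose $F=F'F''$, with both factors vanishing at $(\eta_0,0)$. Since
$F(\eta,0)=0$, we may assume that $F'(\eta,0)=0$ identically. By
\eqref{linear}, the part of $F'$ linear in $\beta$ is a multiple of
$\beta_1$, and $F''(\eta,0)$ divides $D$. By Lemma~\ref{squarefree} there is
$\eta_1$ near $\eta_0$ with $F''(\eta_1,0)=0$ and $dD(\eta_1)\ne0$. The
quadratic part of $F(\eta_1,\beta)$ is then divisible by $\beta_1$.

On the other hand, the matrix defining $D(\eta_1)$ has corank one. Change
the bases $\theta_2,\dots,\theta_g$ and $b_j^{\eta_1}$ so that its row $i=2$
and its column $j=1$ vanish. On the hyperplane $\beta_1=0$, the quadratic
part of $F(\eta_1,\beta)$ is now a non-zero multiple of
$$\beta_2\sum_k\kappa_k\,\dot\theta(\beta)(p_k)\,b_1^{\eta_1}(p_k).$$
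The vector $(\kappa_kb_1^{\eta_1}(p_k))_k$ defines a linear form on the
target of \eqref{iso}, because the column $j=1$ of $A(\eta_1,0)$ vanishes.
This form is not zero: otherwise $h_1/\omega$ would be a non-zero
holomorphic section of the non-trivial bundle $L_{\bar\eta_1}$ of degree
$0$. So the quadratic part does not vanish on $\beta_1=0$, a contradiction.
\end{proof}

\section{The variety of resonances}

Write $Z_s\subset V$ for the slice of $Z$ at $s$. We shall use the following
consequence of Bochner's tube theorem, applied to the reciprocal of a
defining function. If a hypersurface in $V$ misses the tube
$\{\Re\nu\in U\}$ over a connected open set $U\subset H^1(X,\R)$, then it
misses the tube over the convex hull of $U$.

\begin{thm}\label{irred}
The variety $Z/\LL$ is irreducible. If $g\ge2$, so is $Z_s/\LL$ for every
$s\in\C$.
\end{thm}

\begin{proof}
Suppose first that $g\ge2$. Fix $s$ and a general $\omega$. By
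Proposition~\ref{asym} and Hurwitz's theorem, $Z_s$ is neither empty nor all
of $V$. Let $Z_s=Z'\cup Z''$, where $Z'$ and $Z''$ are $\LL$-invariant
hypersurfaces with no common component. We must show that one of them is
empty. By a {\it cone} we mean the set of all sufficiently large
$\alpha\in\Omega$ for which $\C\alpha$ lies in a given small ball about
$\C\omega$.

\begin{lem}\label{dich}
One of $Z'$, $Z''$ misses $\{\alpha+\beta:\alpha\in\mathcal C,\
|\beta|<\epsilon\}$ for some cone $\mathcal C$ and some $\epsilon>0$. The
distance from $\alpha_n$ to the other tends to $0$ whenever $\alpha_n$ tends
to infinity along $\omega$ and stays away from $\Lambda$.
\end{lem}

\begin{proof}
For such a sequence, pass to a subsequence with $\alpha_n=\tau_n+\eta_n$,
$\tau_n\in\Lambda$ and $\eta_n\to\eta_0\notin\Lambda$. Since
$F(\eta_0,0)=0$, Proposition~\ref{asym} shows that
$\dist(\alpha_n,Z_s)\to0$.

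The distances to $Z'$ and $Z''$ cannot both tend to $0$. If they did, the
Weierstrass polynomial of $F_n$ in a fixed small polydisc about $(\eta_0,0)$
would split into two monic factors, each with a zero tending to
$(\eta_0,0)$. By Montel's theorem these would converge, along a subsequence,
to a factorization excluded by Proposition~\ref{germ}.

Fix a small $\delta>0$ and remove from $\Omega$ the open balls of radius
$\delta$ about $\Lambda$. By what we have shown, there are $\epsilon>0$ and
a cone such that, at each remaining point of the cone, one of the two
distances is less than $\epsilon$ and the other exceeds $2\epsilon$. A path
in a smaller cone can be pushed off the balls. So on a smaller cone the
distant hypersurface is always the same one, and it does not depend on
$\delta$. For $|\beta|<\epsilon$, its intersection with $\Omega+\beta$
misses the boundary spheres of the balls in the cone. Since $g\ge2$, it
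misses those balls too, by Hartogs' theorem. Shrinking the cone once more
proves the lemma.
\end{proof}

Let $Z''$ be the distant hypersurface. We claim that
\begin{equation}\label{recede}
\dist(\alpha,Z'')\to\infty\quad\text{as $\alpha$ tends to infinity along }\omega.
\end{equation}
Otherwise there are $\tau_n\in\Lambda$, tending to infinity along $\omega$,
for which the functions $\dist(\tau_n+\nu,Z'')$ converge locally uniformly.
The limit $d(\nu)$ is the distance to a non-empty closed set. The complement
of a hypersurface is pseudoconvex, so $-\log d$ is plurisubharmonic where
$d>0$.

Let $B$ be the open set of $\beta\in\bar\Omega$ for which $d$ has a positive
lower bound on $\Omega+\beta$. It contains $0$ by Lemma~\ref{dich}, and it is
not all of $\bar\Omega$. For $\beta\in B$, Liouville's theorem for
plurisubharmonic functions shows that $d$ is constant on $\Omega+\beta$. It
follows that $d(\beta^*)=0$ at any boundary point $\beta^*$ of $B$, whereas
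$d(0)>0$.

Now $\tau_n-\bar\tau_n\in\LL$, so $d(\nu)$ is also the limit of
$\dist(\bar\tau_n+\nu,Z'')$. Complex conjugation takes $Z_s$ to
$Z_{\bar s}$, so Lemma~\ref{dich} also holds with $\Omega$ and $\bar\Omega$
interchanged. Whichever role $Z''$ plays there, $d$ is either everywhere
positive on $\bar\Omega$ or identically zero on it. This contradiction
proves \eqref{recede}.

Since $\LL$ is a lattice in $iH^1(X,\R)$, it follows from \eqref{recede}
that for each $r>0$ there is $t_0$ such that $Z''$ misses the tube over
$$\{\Re(t\omega)+v:\ t\in\C,\ |t|>t_0,\ |v|<r\}.$$
This set is connected and its convex hull contains the ball $|v|<r$. Hence
$Z''$ is empty, and $Z_s/\LL$ is irreducible.

Next let $Z$ itself be a union of two non-empty invariant hypersurfaces. No
component of $Z$ lies in a slice, so both have open image in the $s$-plane.
These images cover $\C$, and so they overlap. Over the overlap both
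hypersurfaces contain all of $Z$, because the slices are irreducible. Thus
they have a common component, and $Z/\LL$ is irreducible.

Finally let $g=1$, so that $F=\beta_1$. Take $s$ in a disc and $\alpha$ large
and away from $\Lambda$. By Proposition~\ref{asym} there is exactly one
small $\beta$ with $(s,\alpha+\beta)\in Z$, and $Z$ is smooth there. Far
enough out, these points lie on a connected sheet, and so in a single
component $Z^+$ of $Z/\LL$. This component does not depend on the disc or on
the distance kept from $\Lambda$. Interchanging $\Omega$ and $\bar\Omega$
gives a component $Z^-$. By Proposition~\ref{basic}(b), $Z^+$ contains
$\{1\}\times\Omega$ and $Z^-$ contains $\{1\}\times\bar\Omega$. They meet at
the smooth point $(1,0)$, so $Z^+=Z^-$.

Let $Z'$ be the inverse image of another component, and fix $s$. If
$\Re Z'_s$ were unbounded, then for some $\tau_n\to\infty$ in $\Lambda$ the
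sets $Z'_s-\tau_n$ would have a non-empty limit. By Proposition~\ref{asym}
and its conjugate, this limit lies in the discrete set
$\Lambda+\bar\Lambda$. That is impossible, since a curve in $\C^2$ has no
bounded connected component. So $\Re Z'_s$ is bounded, and $Z'_s$ is empty
by the tube theorem. This holds for all $s$, so there is no other component.
\end{proof}

\begin{cor}\label{cont}
Let $s_1$ satisfy one of the following conditions:
\begin{itemize}
\item $\lambda(s_1)$ is the eigenvalue of a Maass cusp form for $\Gamma$;
\item $s_1$ is a pole of a classical Eisenstein series for $\Gamma$;
\item $\Gamma\subset{\rm PSL}_2(\ZZ)$ and $2s_1$ is a non-trivial zero of
$\zeta$.
\end{itemize}
Then there is a loop of characters of $\pi_1$, based at the trivial
character, along which the germ $s(\nu)$ continues analytically up to, but
possibly excluding, the end point, and tends to $s_1$.
\end{cor}

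\begin{proof}
Cusp forms and leading Laurent coefficients at poles of Eisenstein series
are outgoing. The Eisenstein series of PSL$_2(\ZZ)$ has a pole at $s_1$ in
the third case. So $(s_1,0)\in Z$ in all cases. The points of $Z/\LL$ at
which the projection to $V/\LL$ is not a local isomorphism form a proper
analytic subset. By Theorem~\ref{irred} its complement is connected and
dense. It contains a path from $(1,0)$ which tends to $(s_1,0)$.
\end{proof}

In the same way, the pairs $(s,\nu)$ which carry a cusp form make up a
proper analytic subset of $Z/\LL$, of dimension less than $2g$. So almost
every unitary character of $\pi_1$ has no cusp form. This is the behaviour
predicted by Phillips and Sarnak (\cite{PS1}, \cite{PS2}).

\section{The classification of higher order Maass forms}

Fix $s_0\in\C$ and a large $Y$. For a finite dimensional unipotent module
$M$, let $\T(M)$ be the cokernel of $P_s$ acting on germs at $s_0$ of
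holomorphic families $u_s\in H^2(X_Y;M)$. An exact sequence of flat bundles
splits smoothly, so the functor $\T$ is right exact. We extend it to unions
of such modules by taking direct limits. Cusp forms make $\T(\C)$ non-zero.
The next proposition shows that this obstruction disappears when the order
is allowed to increase.

\begin{prop}\label{surj}
We have $\T(\PP)=\T(\I)=0$.
\end{prop}

\begin{proof}
Near $(s_0,0)$, the family $P_{s,\nu}$ is equivalent to the sum of an
identity operator and a holomorphic $k\times(k+m)$ matrix. The $k\times k$
minors generate an ideal with zero set $Z_{\rm c}$. By Theorem~\ref{irred}
and Proposition~\ref{basic}, $Z_{\rm c}$ has dimension less than $2g$ and
meets $\nu=0$ in a discrete set. So its germ projects into a proper analytic
germ in $V$. By the Nullstellensatz the ideal contains a non-zero germ
$p(\nu)$ independent of $s$. Cramer's rule then gives a holomorphic family
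of operators $B_{s,\nu}$ with
\begin{equation}\label{cramer}
P_{s,\nu}B_{s,\nu}=p(\nu).
\end{equation}

Let $\nu_1,\dots,\nu_{2g}$ be the chosen basis of $V$, and put
$x_j(\gamma)=\int_\gamma\nu_j$. Then $\PP=\C[x_1,\dots,x_{2g}]$, and
$\gamma$ acts on it as $\exp\sum x_j(\gamma)\partial_j$, where
$\partial_j=\partial/\partial x_j$. So the operator $P_s$ for $\PP$ is
obtained from $P_{s,\nu}$ by substituting the commuting, locally nilpotent
operators $\partial_j$ for the coordinates of $\nu$. We make the same
substitution in \eqref{cramer}. The operator
$p(\partial_1,\dots,\partial_{2g})$ is surjective on $\PP$, because its
transpose is multiplication by $p$ on formal power series, which is
injective. Hence $\T(\PP)=0$.

For unipotent $M$, the module $M\otimes\PP$ has a finite filtration with
quotients $\PP$. By right exactness $\T(M\otimes\PP)=0$, and so
$\T(\I\otimes\PP)=0$. The map $I\mapsto I\otimes1$ and the product map
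$\I\otimes\PP\to\I$ exhibit $\I$ as a direct summand of $\I\otimes\PP$.
Therefore $\T(\I)=0$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $\Gamma$ be a Fuchsian group of finite covolume, with cusps and of
positive genus, and let $s_0\in\C$.

{\rm(a)} The space $\mathcal A(\lambda(s_0))$ of higher order Maass forms is
spanned by the Laurent coefficients at $s=s_0$ of the series
$E_\ca(z,s;I)$, where $\ca$ runs over the cusps and $I$ over the iterated
integrals in $\I$.

{\rm(b)} Every classical Maass cusp form with eigenvalue $\lambda(s_0)$ is a
linear combination of coefficients of the principal parts at $s_0$ of series
$E_\ca(z,s;I)$ in which $I$ is a product of modular symbols.
\end{thm}

\begin{proof}
Put $\lambda_0=\lambda(s_0)$ and $\epsilon=\lambda(s)-\lambda_0$. Expanding
the equation $(\Delta-\lambda_0)E_\ca=\epsilon E_\ca$ at $s_0$ shows that the
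Laurent coefficients lie in $\mathcal A(\lambda_0)$.

Conversely, let $f\in\mathcal A(\lambda_0)$ with $(\Delta-\lambda_0)^kf=0$.
Let $u(z)$ be the function $\gamma\mapsto f(\gamma z)$ on $\pi_1$. Then $u$
is equivariant and takes values in a finite dimensional submodule of $\I$.
Set
$$u_s=\sum_{j=0}^{k-1}\epsilon^j(\Delta-\lambda_0)^{k-1-j}u,
\qquad\text{so that}\qquad(\Delta-\lambda(s))u_s=-\epsilon^ku.$$
By interior elliptic estimates, $u_s$ and its derivatives have polynomial
growth. For $l\ne0$, integrate the derivative of the Wronskian of $w_l$ and
the $l$-th Fourier coefficient $u_{s,l}$ of $u_s$. This gives
$$u_{s,l}'(Y)-N_lu_{s,l}(Y)=
-\frac{\epsilon^k}{w_l(Y)}\int_Y^\infty u_l(y)w_l(y)\,\frac{dy}{y^2}.$$
Thus $P_su_s=\epsilon^kh_s$ for a holomorphic germ $h_s$.

By Proposition~\ref{surj}, $h_s=P_sv_s$ for a holomorphic germ $v_s$ with
values in a larger finite dimensional submodule of $\I$. The family
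$$U_s=u_s-\epsilon^kv_s$$
lies in $\ker P_s$. By \eqref{eis}, on a punctured neighbourhood of $s_0$,
\begin{equation}\label{final}
U_s=\sum_\ca{\bf E}_\ca\big(z,s;c_\ca(s)\big),\qquad
c_\ca(s)=\frac{(\iota_sU_s)_\ca}{(2s-1)Y^{s-1}}.
\end{equation}
The $c_\ca$ are meromorphic. So each Taylor coefficient of $U_s$ is a finite
linear combination of Laurent coefficients of Eisenstein series.

The germs $1,\epsilon,\dots,\epsilon^{k-1}$ are linearly independent modulo
$\epsilon^k$, and $u$ is the coefficient of $\epsilon^{k-1}$ in $u_s$. Hence
$u$ is a finite linear combination of Taylor coefficients of $U_s$.
Evaluating at the identity of $\pi_1$ gives the required expression for $f$
over $X_Y$. Both sides are real analytic, so it holds on $\HH$. This proves
(a).

If $f$ is a classical cusp form, then $k=1$ and $u$ takes values in the
constants. So we may use $\PP$ in place of $\I$. Moreover $\iota_su=0$, so
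$\iota_sU_s$ is divisible by $\epsilon$. The function $\epsilon/(2s-1)$
vanishes at $s_0$, even when $s_0=1/2$. Hence every $c_\ca$ vanishes at
$s_0$, and only principal parts of the Eisenstein series contribute to
$u=U_{s_0}$ in \eqref{final}. This proves (b).
\end{proof}

The proof gives no bound for the number of modular symbols needed to produce
a given cusp form. It also uses the whole space $H^1(X,\C)$, so it does not
show that the symbols of one prescribed newform suffice when $g\ge2$. It
gives no information on the size of individual modular symbols, which is
what Goldfeld's approach to Szpiro's conjecture requires.

\begin{thebibliography}{CHO}

\bibitem[A]{A} J. Ax, Some topics in differential algebraic geometry I:
Analytic subgroups of algebraic groups, {\it Amer. J. Math.} 94 (1972).

\bibitem[B]{B} A. L. Bukhgeim, Recovering a potential from Cauchy data in
the two-dimensional case, {\it J. Inverse Ill-Posed Probl.} 16 (2008).

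\bibitem[BD]{BD} R. Bruggeman and N. Diamantis, Higher order Maass forms,
arXiv:1003.4116.

\bibitem[C]{C} K.-T. Chen, Iterated path integrals, {\it Bull. Amer. Math.
Soc.} 83 (1977).

\bibitem[CHO]{CHO} G. Chinta, I. Horozov and C. O'Sullivan, Noncommutative
modular symbols and Eisenstein series, arXiv:1704.02305.

\bibitem[DS]{DS} N. Diamantis and R. Sreekantan, Iterated integrals and
higher order automorphic forms, {\it Comment. Math. Helv.} 81 (2006).

\bibitem[F]{F} J. Franke, Harmonic analysis in weighted $L_2$-spaces,
{\it Ann. Sci. \'Ecole Norm. Sup.} 31 (1998).

\bibitem[G]{G} D. Goldfeld, Zeta functions formed with modular symbols,
{\it Proc. Sympos. Pure Math.} 66, Part 1 (1999).

\bibitem[GT]{GT} C. Guillarmou and L. Tzou, Calder\'on inverse problem with
partial data on Riemann surfaces, {\it Duke Math. J.} 158 (2011).

\bibitem[K]{K} P. Kuchment, Analytic and algebraic properties of dispersion
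relations (Bloch varieties) and Fermi surfaces. What is known and unknown,
arXiv:2304.01478.

\bibitem[Ki]{Ki} J. Kirby, The theory of the exponential differential
equations of semiabelian varieties, {\it Selecta Math.} 15 (2009).

\bibitem[KT]{KT} H. Kn\"orrer and E. Trubowitz, A directional
compactification of the complex Bloch variety, {\it Comment. Math. Helv.} 65
(1990).

\bibitem[LP]{LP} P. Lax and R. Phillips, {\it Scattering theory for
automorphic functions}, Princeton University Press, 1976.

\bibitem[O]{O} C. O'Sullivan, {\it Properties of Eisenstein series formed
with modular symbols}, Ph.D. thesis, Columbia University, 1998.

\bibitem[P]{P} Y. N. Petridis, Spectral deformations and Eisenstein series
associated with modular symbols, {\it Int. Math. Res. Not.} 2002, no. 19.

\bibitem[PR1]{PR1} Y. N. Petridis and M. S. Risager, Modular symbols have a
normal distribution, {\it Geom. Funct. Anal.} 14 (2004).

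\bibitem[PR2]{PR2} Y. N. Petridis and M. S. Risager, Dissolving cusp forms:
Higher order Fermi's Golden Rules, arXiv:1003.2820.

\bibitem[PS1]{PS1} R. Phillips and P. Sarnak, On cusp forms for co-finite
subgroups of PSL$(2,\R)$, {\it Invent. Math.} 80 (1985).

\bibitem[PS2]{PS2} R. Phillips and P. Sarnak, Cusp forms for character
varieties, {\it Geom. Funct. Anal.} 4 (1994).

\end{thebibliography}

\end{document}
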